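\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\epsilon}

\title[The sixth moment of Hecke--Maass forms]{A large sieve inequality and the sixth moment of Hecke--Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Iwaniec and Sarnak conjectured that the $L^p$-norms of a Hecke--Maass cusp form on a compact set grow more slowly than any power of its spectral parameter $t$. For the modular surface this is known when $p\le4$. We prove it on average over the spectrum for all $p$ up to the critical exponent $6$, and on the whole surface. It follows that almost all forms have sup-norm $O(t^{1/3+\eps})$, which improves Jung's exponent $3/8$. The proof combines decoupling for the light cone with a spectral large sieve inequality for sparse sequences in short intervals.
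\end{abstract}

\maketitle

\section{Norms of Hecke--Maass forms}

Let $\HH$ be the hyperbolic plane with measure $d\mu=dx\,dy/y^2$, and let $\Gamma={\rm PSL}(2,\ZZ)$. We fix an orthonormal basis $\{u_j\}$ of the cuspidal part of $L^2(\Gamma\backslash\HH)$ consisting of real-valued Hecke--Maass forms, with Laplace eigenvalues $1/4+t_j^2$, $t_j>0$. The $L^p$-norm problem is to determine how fast $\|u_j\|_p$ can grow with $t_j$.

On any compact surface, Sogge \cite{Sog88} proved that a normalized eigenfunction of frequency $t$ has $L^p$-norm $O(t^{1/4-1/(2p)})$ for $2\le p\le6$ and $O(t^{1/2-2/p})$ for $p\ge6$. The exponent $p=6$ is called critical: it is the only one at which concentration along a geodesic and concentration at a point are both extremal. In negative curvature far more is expected, see \cite{IS95} and \cite[Conj.~4]{Sar03}.

\begin{conjecture}[Iwaniec--Sarnak]\label{conj}
For every compact $\mathcal K\subset\Gamma\backslash\HH$, every $2\le p\le\infty$ and every $\eps>0$ we have $\|u_j\|_{L^p(\mathcal K)}\ll_{\mathcal K,\eps}t_j^{\eps}$.
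\end{conjecture}

For $p=4$, Humphries and Khan \cite{HK22} obtained the bound $t_j^{3/152+\eps}$ through triple product $L$-functions, and Ki \cite{Ki23} proved the conjectured bound. For $p=\infty$, Iwaniec and Sarnak \cite{IS95} proved the bound $t_j^{5/12+\eps}$. Jung \cite{Jun16} lowered it to $t_j^{3/8+\eps}$, on compact sets, for a subsequence of density one. Interpolation with Ki's theorem gives at $p=6$ the exponent $5/36$ for all forms and $1/8$ for almost all forms. For power savings that come from Kakeya--Nikodym estimates see \cite{GWX25,HH26}, and for the $L^6$-norm of holomorphic forms see \cite{GL26}. To our knowledge, Conjecture \ref{conj} has not been proved for any $p>4$, even for a subsequence of positive density.

\subsection{Statement of results}
Our main theorem establishes Conjecture \ref{conj} on average at the critical exponent. It is unconditional, and the cusp is included.

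\begin{theorem}\label{main}
For $T\ge1$ and $\eps>0$ we have
\[
\sum_{t_j\le T}\int_{\Gamma\backslash\HH}|u_j(z)|^6\,d\mu(z)\ll_\eps T^{2+\eps}.
\]
\end{theorem}

The sum has $\sim T^2/12$ terms, each of which is $\gg1$ by H\"older's inequality. The exponent $2$ is therefore optimal. We deduce the following bounds for individual forms, with norms taken over $\Gamma\backslash\HH$.

\begin{theorem}\label{sup}
Let $\delta,\eps>0$. All but $O_{\delta,\eps}(T^{2-6\delta+\eps})$ of the forms with $T/2<t_j\le T$ satisfy
\[
\|u_j\|_p\ll
\begin{cases}
t_j^{\delta},&2\le p\le6,\\
t_j^{1/3-2/p+\delta},&6\le p\le\infty.
\end{cases}
\]
In particular, $\|u_j\|_\infty\ll t_j^{1/3+\delta}$ along a subsequence of density one.
\end{theorem}

\begin{remark}
The exponent $1/3$ matches Blomer's bound for Eisenstein series on compact sets \cite{Blo20}. Jung's exponent $3/8$ holds for almost all forms in windows of length $T^{1/3}$, whereas we average over a dyadic range. We do not prove Conjecture \ref{conj} for every form at any $p>4$.
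\end{remark}

The arithmetic input is a large sieve inequality for the Fourier coefficients $\rho_j(m)$, normalized as in \eqref{fourier}. We write $\|a\|_1$ and $\|a\|_2$ for the $\ell^1$ and $\ell^2$ norms of a sequence.

\begin{theorem}\label{sieve}
Let $T,U\ge1$ and $1\le M\le TU$. For complex numbers $a_m$ supported on $M\le m\le M+U$ we have
\[
\sum_{t_j\le T}\frac1{\cosh\pi t_j}\Big|\sum_m a_m\rho_j(m)m^{-it_j}\Big|^2
\ll_\eps (T^2+U)\|a\|_2^2+TU^\eps\|a\|_1^2 .
\]
\end{theorem}

\begin{remark}
For sequences supported on $[1,N]$, the spectral large sieve of Deshouillers and Iwaniec \cite{DI82} has the constant $T^2+N^{1+\eps}$. Versions with the twist $m^{-it_j}$ are due to Deshouillers--Iwaniec \cite{DI86}, Luo \cite{Luo95} and Qi--Qiao \cite{QQ26}. We need $m$ as large as $T^3$, where a constant of size $N$ loses a factor $T$. In Theorem \ref{sieve} only the length of the interval appears.
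\end{remark}

The two halves of the proof fit together as follows. On a compact set the Fourier series of $u_j$ has about $T$ significant terms. Decoupling reduces its $L^6$-norm to that of blocks of $T^{1/2}$ consecutive terms. If $n_1,n_2,n_3$ lie in one block and have a given sum, their product takes $O(T)$ values, all in an interval of length $O(T^2)$. For such sequences Theorem \ref{sieve} loses only a factor $T^\eps$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:sieve} we prove Theorem \ref{sieve}, and in Section \ref{sec:short} we apply it to short exponential sums. Section \ref{sec:dec} contains the harmonic analysis. Theorems \ref{main} and \ref{sup} are proved in Sections \ref{sec:main} and \ref{sec:sup}. Throughout, $e(x)=e^{2\pi ix}$ and $\langle x\rangle=1+|x|$. Implied constants may depend on $\eps$, whose value may change from line to line.

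\section{Preliminaries}\label{sec:prelim}

For the theory of Maass forms we refer to \cite{Iwa02}. Put $s_j=1/2+it_j$, and recall that $t_j>1$ for the modular group. We have
\begin{equation}\label{fourier}
u_j(z)=2\sqrt y\sum_{n\ne0}\rho_j(n)K_{it_j}(2\pi|n|y)e(nx),
\end{equation}
where $\rho_j(\pm n)=\rho_j(\pm1)\lambda_j(n)$ for $n\ge1$ and $|\rho_j(-1)|=|\rho_j(1)|$. The Hecke eigenvalues satisfy $\lambda_j(n)\ll n$ and
\begin{equation}\label{hecke}
\lambda_j(m)\lambda_j(n)=\sum_{d\mid(m,n)}\lambda_j(mn/d^2).
\end{equation}
We work with the coefficients
\[
c_j(n)=\pi^{-s_j}\Gamma(s_j)\rho_j(n)|n|^{-it_j}.
\]
Here $|\pi^{-s_j}\Gamma(s_j)|^2=1/\cosh\pi t_j$. The theorem of Hoffstein and Lockhart \cite{HL94} states that
\begin{equation}\label{HL}
|c_j(1)|\ll t_j^\eps .
\end{equation}
Let $P(z,\xi)=y/|z-\xi|^2$ be the Poisson kernel. By \eqref{basset}, the expansion \eqref{fourier} can be written as
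\begin{equation}\label{poisson}
u_j(z)=\sum_{n\ne0}c_j(n)I_{s_j}(n,z),\qquad I_s(n,z)=\int_\RR P(z,\xi)^se(n\xi)\,d\xi .
\end{equation}

Let $G={\rm PSL}(2,\RR)$ and $n_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. We normalize Haar measure so that $g\mapsto u_j(gi)$ has norm $1$ in $L^2(\Gamma\backslash G)$. These functions generate mutually orthogonal irreducible subrepresentations, see \cite[Ch.~2]{Bum97}. The $j$-th one is isomorphic to the principal series on $L^2(\RR)$ given by
\[
(\pi_j(g)v)(\xi)=|(g^{-1})'(\xi)|^{s_j}\,v(g^{-1}\xi).
\]
The spherical vector $v_j^\circ(\xi)=(1+\xi^2)^{-s_j}$ satisfies $\pi_j(g)v_j^\circ=P(gi,\cdot)^{s_j}$. Let $\iota_j:L^2(\RR)\to L^2(\Gamma\backslash G)$ be the intertwining map that sends $v_j^\circ$ to $u_j$. Then $\|\iota_jv\|_2=\pi^{-1/2}\|v\|_2$. For $m\neq 0$ and every smooth vector $v$, in particular for $v\in C_c^\infty(\RR)$, we have
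\begin{equation}\label{whittaker}
\int_0^1(\iota_jv)(n_xg)e(-mx)\,dx=c_j(m)\int_\RR(\pi_j(g)v)(\xi)e(m\xi)\,d\xi .
\end{equation}
Indeed, for translates of $v_j^\circ$ this is \eqref{poisson}. The translates span a dense subspace of the smooth vectors, and both sides are continuous in $v$, the right side after one integration by parts.

We also need the decoupling theorem of Bourgain and Demeter for the cone.

\begin{theorem}[{\cite[Th.~1.2]{BD15}}]\label{BD}
Fix $0<\alpha<\alpha'$. Let $0<\delta\le1$ and let $J_\ell$ be disjoint arcs of $\RR/2\pi\ZZ$ of length $\delta^{1/2}$. Suppose that the Fourier transform of $F_\ell\in L^6(\RR^3)$ is supported in the $\delta$-neighbourhood of
\[
\{\sigma(1,\cos\theta,\sin\theta):\ \alpha\le\sigma\le\alpha',\ \theta\in J_\ell\}.
\]
Then
\[
\Big\|\sum_\ell F_\ell\Big\|_6\ll\delta^{-\eps}\Big(\sum_\ell\|F_\ell\|_6^2\Big)^{1/2}.
\]
\end{theorem}
In \cite{BD15} the range of $\sigma$ is $[1,2]$. The general case follows by a smooth partition in the first frequency variable and dilation.

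\section{A large sieve inequality}\label{sec:sieve}

We prove Theorem \ref{sieve} by estimating in two ways the norm of a period along a thickened closed horocycle. The upper bound comes from counting matrices. The lower bound comes from Bessel's inequality and a test vector, in the manner of Bernstein and Reznikov \cite{BR10}.

Let $0<\kappa<1/10$ be an absolute constant, to be fixed in Lemma \ref{spec}. Put $S=U/T$, $\eta=\kappa/T$ and
\[
\mathcal B=\{(p,q):|p|\le S,\ |q-1|\le\eta\},\qquad
b_{p,q}=\begin{pmatrix}1/q&0\\p&q\end{pmatrix}.
\]
The bottom row of $g=n_xb_{p,q}$ is $(p,q)$, and in these coordinates Haar measure is a constant multiple of $dx\,dp\,dq$. With $A(x)=\sum_ma_me(-mx)$ we define, for $\phi\in L^2(\Gamma\backslash G)$,
\[
\Lambda_a(\phi)=\frac1{|\mathcal B|}\int_{\mathcal B}\int_0^1A(x)\phi(n_xb_{p,q})\,dx\,dp\,dq .
\]

\subsection{The geometric side}

\begin{lemma}\label{geom}
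The norm of the functional $\Lambda_a$ satisfies
\[
U\|\Lambda_a\|^2\ll(T^2+U)\|a\|_2^2+TU^\eps\|a\|_1^2 .
\]
\end{lemma}

\begin{proof}
Let $E=\{n_xb_{p,q}:0\le x<1,\ (p,q)\in\mathcal B\}$ and $\mathfrak m(g)=\#\{\gamma\in\Gamma:\gamma g\in E\}$. Folding gives $\int_E|\phi|^2\mathfrak m^{-1}dg\le\|\phi\|_2^2$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{CS}
\|\Lambda_a\|^2\ll|\mathcal B|^{-2}\int_{\mathcal B}\int_0^1|A(x)|^2\,\mathfrak m(n_xb_{p,q})\,dx\,dp\,dq .
\end{equation}
Suppose that $n_xb_{p,q}\in E$ and $\gamma n_xb_{p,q}=n_{x'}b_{p',q'}\in E$. We choose the sign of $\gamma$ so that this is an identity of matrices, and let $(c,d)$ be its bottom row. Comparing bottom rows we find
\[
cx+d=q'/q,\qquad c=qp'-pq'.
\]
Thus $|cx+d-1|\le3\eta$ and $|c|\le3S$. For given $x$, the integer $c$ determines $d$, and the condition $0\le x'<1$ then determines $\gamma$. Therefore
\[
\mathfrak m(n_xb_{p,q})\le1+2\,\#\{1\le c\le3S:\ {\rm dist}(cx,\ZZ)\le3\eta\}.
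\]
For each $c\ge1$, orthogonality of the additive characters modulo $c$ gives
\[
\int_{|w|\le3\eta/c}\ \sum_{r\bmod c}\Big|A\Big(\frac rc+w\Big)\Big|^2dw
\le6\eta\sum_{m\equiv m'\bmod c}|a_ma_{m'}| .
\]
We sum over $c\le3S$. A pair with $m=m'$ occurs at most $3S$ times. A pair with $m\ne m'$ occurs $O(U^\eps)$ times, because $c$ divides $m-m'$. So \eqref{CS} yields
\[
\|\Lambda_a\|^2\ll|\mathcal B|^{-1}\big((1+\eta S)\|a\|_2^2+\eta U^\eps\|a\|_1^2\big).
\]
Since $|\mathcal B|=4\eta S=4\kappa U/T^2$, the lemma follows.
\end{proof}

\subsection{The spectral side}
Fix a smooth $\varphi\ge0$ supported in $[-1,1]$ with integral $1$. Our test vector, which does not depend on $j$, is
\[
v(\zeta)=\frac U\kappa\,\varphi\Big(\frac{U\zeta}\kappa\Big)e(-M\zeta).
\]

\begin{lemma}\label{spec}
If $\kappa$ is small enough, then for each $t_j\le T$ there is an entire function $w_j$, independent of $a$, such that
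\[
\Lambda_a(\iota_jv)=\sum_ma_mc_j(m)w_j(m),
\]
and $|w_j(m)-1|\le1/2$ for all complex $m$ with $|m-M|\le2U$.
\end{lemma}

\begin{proof}
For $(p,q)\in\mathcal B$ and $|\zeta|\le\kappa/U$ we have $|p\zeta+q-1|\le2\kappa/T$. We apply \eqref{whittaker} and substitute $\xi=b_{p,q}\zeta=\zeta/(q(p\zeta+q))$. This gives the stated identity with
\[
w_j(m)=\frac1{|\mathcal B|}\int_{\mathcal B}\int_\RR\frac U\kappa\varphi\Big(\frac{U\zeta}\kappa\Big)
(p\zeta+q)^{2s_j-2}\,e(m\xi-M\zeta)\,d\zeta\,dp\,dq .
\]
Since $t_j\le T$, we have $(p\zeta+q)^{2s_j-2}=1+O(\kappa)$. Also $\xi=\zeta(1+O(\kappa/T))$, so
\[
m\xi-M\zeta=(m-M)\xi+M(\xi-\zeta)\ll\kappa+\frac{\kappa^2M}{TU}\ll\kappa .
\]
These implied constants are absolute and independent of $\kappa$. Hence $w_j(m)$ is an average of quantities $1+O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sieve}]
Let $Q$ denote the right side of the claimed inequality. The functions $\iota_jv$ are orthogonal and $\|\iota_jv\|_2^2\asymp U$. Bessel's inequality and Lemma \ref{geom} give
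\begin{equation}\label{bessel}
\sum_j|\Lambda_{a'}(\iota_jv)|^2\ll Q
\end{equation}
for every sequence $a'$ with $|a'_m|\le|a_m|$. By Lemma \ref{spec} and Cauchy's estimates,
\[
\frac1{w_j(m)}=\sum_{k\ge0}\omega_{j,k}\Big(\frac{m-M}U\Big)^k,\qquad|\omega_{j,k}|\le2^{1-k}.
\]
Put $a^{(k)}_m=a_m((m-M)/U)^k$. Then
\[
\Big|\sum_ma_mc_j(m)\Big|\le\sum_{k\ge0}2^{1-k}\,|\Lambda_{a^{(k)}}(\iota_jv)| .
\]
Minkowski's inequality and \eqref{bessel} give $\sum_{t_j\le T}|\sum_ma_mc_j(m)|^2\ll Q$, as required.
\end{proof}

\section{The sixth moment of short exponential sums}\label{sec:short}

We now linearize products of Hecke eigenvalues by means of \eqref{hecke}, as Luo and Sarnak \cite{LS95} did for products of two.

\begin{proposition}\label{short}
Let $T\ge1$ and let $\mathcal I\subset[1,2T]$ consist of $H\ge1$ consecutive integers. Then
\[
\sum_{t_j\le T}\int_0^1\Big|\sum_{n\in\mathcal I}c_j(n)e(n\xi)\Big|^6d\xi\ll T^\eps(T^2+TH^2)H^3 .
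\]
\end{proposition}

\begin{proof}
For $\mathbf n=(n_1,n_2,n_3)\in\mathcal I^3$, let $\nu_d(\mathbf n)$ be the number of factorizations $d=d_1d_2$ with $d_1\mid(n_1,n_2)$ and $d_2\mid(n_1n_2/d_1^2,n_3)$. Then $\nu_d(\mathbf n)\ll T^\eps$. Two applications of \eqref{hecke} give
\[
c_j(n_1)c_j(n_2)c_j(n_3)=c_j(1)^2\sum_d\nu_d(\mathbf n)\,d^{-2it_j}c_j(n_1n_2n_3/d^2).
\]
Define
\[
a_m^{h,d}=\sum_{\substack{\mathbf n\in\mathcal I^3,\ n_1+n_2+n_3=h\\ n_1n_2n_3=d^2m}}\nu_d(\mathbf n),\qquad
\Sigma_d=\sum_h\sum_{t_j\le T}\Big|\sum_ma_m^{h,d}c_j(m)\Big|^2 .
\]
We apply Parseval's identity to the cube of the exponential sum, then \eqref{HL} and Minkowski's inequality in $d$. This bounds the left side of the proposition by
\begin{equation}\label{mink}
T^\eps\Big(\sum_d\Sigma_d^{1/2}\Big)^2 .
\end{equation}

Fix $h$ and $d$. If $n_1+n_2+n_3=h$, we write $n_i=h/3+x_i$, so that $|x_i|\le H$ and $x_1+x_2+x_3=0$. Then
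\[
n_1n_2n_3-(h/3)^3=-\frac h6(x_1^2+x_2^2+x_3^2)+x_1x_2x_3 ,
\]
which is at most $5TH^2$ in absolute value. So $a^{h,d}$ is supported in an interval of length at most $10TH^2$ inside $[1,8T^3]$. Theorem \ref{sieve} therefore applies with $U=10TH^2+8T^2$.

The divisor bound gives $a^{h,d}_m\ll T^\eps$, whence $\|a^{h,d}\|_2^2\ll T^\eps\|a^{h,d}\|_1$. At most $H^2$ triples have sum $h$, whence $\|a^{h,d}\|_1\ll T^\eps H^2$. It follows that
\begin{equation}\label{Sigmad}
\Sigma_d\ll T^\eps(T^2+TH^2)\sum_h\|a^{h,d}\|_1\ll T^\eps(T^2+TH^2)N_d ,
\end{equation}
where $N_d$ is the number of $\mathbf n\in\mathcal I^3$ with $\nu_d(\mathbf n)\ne0$.

It remains to sum over $d$. Given $d_1,d_2$ as above, put $k_1=d_1$ and write $d_2=k_2k_3$ with $k_2\mid n_1/d_1$ and $k_3\mid n_2/d_1$. Then $k_1k_2\mid n_1$, $k_1k_3\mid n_2$ and $k_2k_3\mid n_3$. Let $r(k)$ be the number of multiples of $k$ in $\mathcal I$, and let $B$ be the finite symmetric matrix with entries $r(k_1k_2)^{1/2}$. We obtain
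\[
\sum_dN_d^{1/2}\le\sum_{k_1,k_2,k_3}\big(r(k_1k_2)r(k_2k_3)r(k_3k_1)\big)^{1/2}
={\rm Tr}\,B^3\le({\rm Tr}\,B^2)^{3/2}.
\]
Finally ${\rm Tr}\,B^2=\sum_{n\in\mathcal I}\#\{(k_1,k_2):k_1k_2\mid n\}\ll T^\eps H$. Together with \eqref{mink} and \eqref{Sigmad} this proves the proposition.
\end{proof}

\section{Decoupling for the Poisson transform}\label{sec:dec}

For $s=1/2+it$ and bounded $f$ we define
\[
\mathcal P_tf(z)=\int_\RR f(\xi)P(z,\xi)^{s+1}d\xi .
\]
We take the exponent $s+1$, rather than $s$, so that the kernel decays like $|\xi|^{-3}$. Lemma \ref{reduce} will show that this transform still controls $u_j$. In the coordinates $(x,y)$ let
\[
D=[0,1]\times[1/2,1],\qquad D'=[-1,2]\times[1/4,2].
\]
In this section $T$ is large, $T/2\le t\le T$ and $L=T^{1/2}$.

\begin{proposition}\label{dec}
Let $f(\xi)=\sum_nb_ne(n\xi)$, where the $b_n$ are complex numbers that vanish for $|n|>2T$. For $k\in\ZZ$ let $f_k$ be the part of this sum with $kL\le n<(k+1)L$. Then
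\[
\int_D|\mathcal P_tf|^6d\mu\ll T^{-2+\eps}\sum_k\int_0^1|f_k(\xi)|^6d\xi .
\]
\end{proposition}

We normalize $f$ so that $\sum_k\int_0^1|f_k|^6=1$. Then $|b_n|\le1$ and $\|f\|_\infty\ll T$. Fix $\beta\in C_c^\infty(-1,1)$ with $\sum_{\ell\in\ZZ}\beta(w-\ell)=1$. We have $\mathcal P_tf=\sum_\ell v_\ell$, where
\[
v_\ell(z)=\int_\RR f(\xi)\beta(L\xi-\ell)P(z,\xi)^{s+1}d\xi .
\]
For $r\in\ZZ$ put $\mathcal L_r=\{\ell:r\le\ell/L<r+1\}$ and $R=\langle r\rangle$. The next two lemmas are uniform in $r$.

The first is a decoupling inequality with variable coefficients. General results of this kind are in \cite{BHS20,ILX22}. Here we can use Theorem \ref{BD} directly, through the classical correspondence between eigenfunctions on $\HH$ and homogeneous solutions of the wave equation, cf.\ \cite{Tat01}.

\begin{lemma}\label{cone}
We have
\[
\Big\|\sum_{\ell\in\mathcal L_r}v_\ell\Big\|_{L^6(D)}
\ll T^\eps R\Big(\sum_{\ell\in\mathcal L_r}\|v_\ell\|_{L^6(D')}^2\Big)^{1/2}+R^{-2}T^{-1}.
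\]
\end{lemma}

\begin{proof}
With $\theta=2\arctan\xi$, put
\[
\Omega(\xi)=(1,\cos\theta,\sin\theta),\qquad X(z)=\frac1{2y}\big(|z|^2+1,\ |z|^2-1,\ -2x\big).
\]
Their Euclidean inner product is $X(z)\cdot\Omega(\xi)=((1+\xi^2)P(z,\xi))^{-1}$. The map $(\varrho,z)\mapsto\varrho X(z)$ is a diffeomorphism from $(0,\infty)\times\HH$ onto the interior of the forward light cone. For $X$ in this cone define
\[
V_\ell(X)=\int_\RR g_\ell(\xi)(X\cdot\Omega(\xi))^{-s-1}d\xi,\qquad
g_\ell(\xi)=\frac{f(\xi)\beta(L\xi-\ell)}{(1+\xi^2)^{s+1}} .
\]
Then $V_\ell(\varrho X(z))=\varrho^{-s-1}v_\ell(z)$ and $\sum_{\ell\in\mathcal L_r}\|g_\ell\|_1\ll R^{-3}T$.

Fix $\Psi\in C_c^\infty(\RR^3)$ that equals $1$ on the image of $[1,2]\times D$ and is supported in the image of $[1/2,3]\times D'$. Then
\begin{equation}\label{transfer}
\Big\|\sum_{\ell\in\mathcal L_r}v_\ell\Big\|_{L^6(D)}\ll\Big\|\sum_{\ell\in\mathcal L_r}\Psi V_\ell\Big\|_6,
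\qquad\|\Psi V_\ell\|_6\ll\|v_\ell\|_{L^6(D')} .
\end{equation}
For $X\in{\rm supp}\,\Psi$ and $\xi\in\RR$, the numbers $X\cdot\Omega(\xi)$ lie in a fixed compact subset of $(0,\infty)$. Fix $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on that set. By Fourier inversion,
\[
\chi(w)w^{-s-1}=\int_\RR h(\sigma)e(-\sigma w)\,d\sigma,\qquad
h(\sigma)=\int_0^\infty\frac{\chi(w)}{w^{3/2}}e^{i(2\pi\sigma w-t\log w)}dw .
\]
Clearly $h\ll1$. Integration by parts gives absolute constants $0<\alpha<\alpha'$ such that $h(\sigma)\ll(T+|\sigma|)^{-10}$ outside $[\alpha T,\alpha'T]$.

Let $\widetilde\Psi$ be obtained from $\Psi$ by cutting off its Fourier transform smoothly to the ball of radius $T^\eps$, so that $\|\Psi-\widetilde\Psi\|_6\ll T^{-10}$. For $X\in\RR^3$ we set
\[
F_\ell(X)=\widetilde\Psi(X)\int_\RR g_\ell(\xi)\int_{\alpha T}^{\alpha'T}h(\sigma)e(-\sigma X\cdot\Omega(\xi))\,d\sigma\,d\xi .
\]
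The double integral is $O(T\|g_\ell\|_1)$ everywhere, and it equals $V_\ell+O(T^{-9}\|g_\ell\|_1)$ on ${\rm supp}\,\Psi$. Hence
\begin{equation}\label{error}
\sum_{\ell\in\mathcal L_r}\|F_\ell-\Psi V_\ell\|_6\ll R^{-3}T^{-8}.
\end{equation}

Let $\delta=16T^{\eps-1}$, and let $J_\ell$ be the arc of length $\delta^{1/2}$ centred at $2\arctan(\ell/L)$. The function $X\mapsto F_\ell(-X/T)$ satisfies the support condition of Theorem \ref{BD}. For $\ell\in\mathcal L_r$ the centres lie in an arc of length $2$, and consecutive ones are $\gg R^{-2}L^{-1}$ apart. We can therefore split $\mathcal L_r$ into $O(R^2T^\eps)$ residue classes, in each of which the arcs are disjoint. Theorem \ref{BD} for each class, and Cauchy--Schwarz over the classes, give
\[
\Big\|\sum_{\ell\in\mathcal L_r}F_\ell\Big\|_6\ll T^\eps R\Big(\sum_{\ell\in\mathcal L_r}\|F_\ell\|_6^2\Big)^{1/2}.
\]
The lemma now follows from \eqref{transfer} and \eqref{error}.
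\end{proof}

The second lemma uses the fact that, at a given point $z$, each $v_\ell$ essentially depends on only $O(1)$ of the blocks $f_k$.

\begin{lemma}\label{packet}
We have $\displaystyle\sum_{\ell\in\mathcal L_r}\|v_\ell\|_{L^6(D')}^6\ll R^{-16}T^{-3}$.
\end{lemma}

\begin{proof}
Let $\ell\in\mathcal L_r$ and $z\in D'$. We define $\omega=\omega_\ell(z)$ and $W=W_{\ell,z}$ by
\[
\omega=\frac t\pi\,\Re\frac1{\ell/L-z},\qquad
\beta(L\xi-\ell)P(z,\xi)^{s+1}=R^{-3}e(-\omega\xi)W(L\xi-\ell).
\]
For $|\xi-\ell/L|\le1/L$ we have $P(z,\xi)\asymp R^{-2}$, and every $\xi$-derivative of $\log P(z,\xi)$ is bounded. The phase $t\log P(z,\xi)+2\pi\omega\xi$ is stationary at $\xi=\ell/L$, and $t\le L^2$. Consequently $W$ is supported in $[-1,1]$ and $W^{(i)}\ll_i1$ for all $i\ge0$, uniformly in $\ell$, $z$ and $T$.

Fix $\psi\in C_c^\infty(-1,2)$ equal to $1$ on $[0,1]$, and define $W_k$ by
\[
\widehat W_k(\tau)=\widehat W(\tau)\,\psi(\omega/L-k-\tau).
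\]
The rapid decay of $\widehat W$ and its derivatives gives $W_k(w)\ll\langle k-\omega/L\rangle^{-2}\langle w\rangle^{-2}$. The integral of $f_k(\xi)e(-\omega\xi)W(L\xi-\ell)$ involves $\widehat W$ only at the points $(\omega-n)/L$ with $kL\le n<(k+1)L$, and there $\widehat W=\widehat W_k$. Thus
\[
v_\ell(z)=R^{-3}\sum_k\int_\RR f_k(\xi)e(-\omega\xi)W_k(L\xi-\ell)\,d\xi .
\]
By H\"older's inequality,
\begin{equation}\label{holder}
|v_\ell(z)|^6\ll R^{-18}L^{-5}\sum_k\Big\langle k-\frac{\omega_\ell(z)}L\Big\rangle^{-2}
\int_\RR\frac{|f_k(\xi)|^6}{\langle L\xi-\ell\rangle^{2}}\,d\xi .
\end{equation}

The injective holomorphic map $z\mapsto1/(\ell/L-z)$ has Jacobian $\asymp R^{-4}$ on $D'$, and the image of $D'$ has diameter $O(R^{-2})$. Using it as a change of variables we get
\[
\int_{D'}\Big\langle k-\frac{\omega_\ell(z)}L\Big\rangle^{-2}d\mu(z)\ll R^4\cdot R^{-2}\cdot\frac Lt\ll\frac{R^2}L .
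\]
Moreover $\sum_{\ell\in\mathcal L_r}\langle L\xi-\ell\rangle^{-2}\ll\langle\xi-r\rangle^{-2}$, and periodicity gives
\[
\int_\RR|f_k(\xi)|^6\langle\xi-r\rangle^{-2}d\xi\ll\int_0^1|f_k(\xi)|^6d\xi .
\]
Integrating \eqref{holder} over $D'$ and summing over $\ell\in\mathcal L_r$, we obtain the bound $R^{-16}L^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
The set $\mathcal L_r$ has $O(L)$ elements. By H\"older's inequality and Lemma \ref{packet},
\[
\Big(\sum_{\ell\in\mathcal L_r}\|v_\ell\|_{L^6(D')}^2\Big)^{1/2}\ll L^{1/3}R^{-8/3}T^{-1/2}=R^{-8/3}T^{-1/3}.
\]
Lemma \ref{cone} and the triangle inequality then give
\[
\|\mathcal P_tf\|_{L^6(D)}\ll T^{-1/3+\eps}\sum_{r\in\ZZ}\langle r\rangle^{-5/3}\ll T^{-1/3+\eps}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

For $Y=1,2,4,8,\dots$ we put
\[
f_{j,Y}(\xi)=\sum_{0<|n|\le2T/Y}c_j(n)e(nY\xi).
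\]
This sum is empty when $Y>2T$.

\begin{lemma}\label{reduce}
For $t_j\le T$ and $z\in D$ we have
\[
|u_j(Yz)|\ll Y^{1/2}|\mathcal P_{t_j}f_{j,Y}(z)|+1 .
\]
\end{lemma}

\begin{proof}
By \eqref{poisson} and \eqref{shift}, at every point of $\HH$,
\[
s_ju_j(z)-y\,\partial_yu_j(z)=2s_jy\sum_{n\ne0}c_j(n)I_{s_j+1}(n,z).
\]
Since $u_j$ is real, the imaginary part of the left side is $t_ju_j(z)$. Evaluating at $Yz$ with $z\in D$, we deduce that
\[
|u_j(Yz)|\le3Y\Big|\sum_{n\ne0}c_j(n)I_{s_j+1}(n,Yz)\Big|.
\]
A change of variables gives $I_{s+1}(n,Yz)=Y^{-s}I_{s+1}(nY,z)$. So the terms with $|n|Y\le2T$ add up to $Y^{-s_j}\mathcal P_{t_j}f_{j,Y}(z)$. For the other terms we use $c_j(n)\ll T|n|$ and \eqref{decay}. Their contribution is
\[
\ll\sum_{|n|Y>2T}Y^{1/2}T|n|\,e^{\pi T/2-\pi|n|Y/2}\ll\sum_{m\ge1}m^2e^{-\pi m/4}\ll1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each cusp form is bounded, so it is enough to treat $T/2<t_j\le T$ for large $T$. The boxes $\mathcal S_Y=[0,1]\times[Y/2,Y]$ cover a fundamental domain. The set $YD$ consists of $Y$ integer translates of $\mathcal S_Y$. By Lemma \ref{reduce},
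\begin{equation}\label{box}
\int_{\mathcal S_Y}|u_j|^6d\mu=\frac1Y\int_D|u_j(Yz)|^6d\mu(z)
\ll Y^2\int_D|\mathcal P_{t_j}f_{j,Y}|^6d\mu+\frac1Y .
\end{equation}
Summed over $j$ and $Y$, the last term contributes $O(T^2)$ by Weyl's law.

Let $Y\le2T$. We apply Proposition \ref{dec} to $f_{j,Y}$. Its $k$-th block is the sum over
\[
\mathcal I_k=\{n\ne0:\ |n|Y\le2T,\ kL\le nY<(k+1)L\},\qquad L=T^{1/2}.
\]
This set does not depend on $j$. It consists of $H_k\le1+L/Y$ consecutive integers of the same sign, and $\sum_kH_k\le4T/Y$. Since $c_j(-n)=\pm c_j(n)$ with a sign that depends only on $j$, Proposition \ref{short} applies to each nonempty $\mathcal I_k$. As $H_k^2\ll T$, we obtain
\begin{align*}
Y^2\sum_{T/2<t_j\le T}\int_D|\mathcal P_{t_j}f_{j,Y}|^6d\mu
&\ll Y^2\,T^{-2+\eps}\sum_kT^2H_k^3\\
&\ll T^\eps Y^2\cdot\frac TY\Big(1+\frac T{Y^2}\Big)=T^\eps\Big(TY+\frac{T^2}Y\Big).
\end{align*}
We insert this in \eqref{box} and sum over the powers of two $Y\le2T$. The total is $O(T^{2+\eps})$.
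\end{proof}

\section{Norms of almost all forms}\label{sec:sup}

\begin{lemma}\label{bern}
For every $j$ we have $\|u_j\|_\infty\ll t_j^{1/3}\|u_j\|_6$.
\end{lemma}

\begin{proof}
Let $z$ lie in the standard fundamental domain. If $y>2t_j$, then periodicity and Lemma \ref{reduce} with $T=t_j$ give $u_j(z)\ll1\ll\|u_j\|_6$.

Suppose that $y\le2t_j$, and let $B(z)$ be the hyperbolic disc of radius $1/(10t_j)$ about $z$. By the mean value property of eigenfunctions \cite[Ch.~1]{Iwa02},
\[
\int_{B(z)}u_j\,d\mu=u_j(z)\int_{B(i)}(\Im w)^{s_j}d\mu(w).
\]
On $B(i)$ we have $|(\Im w)^{s_j}-1|\le1/2$, and $\mu(B(i))\asymp t_j^{-2}$. H\"older's inequality gives
\[
|u_j(z)|^6\ll t_j^2\int_{B(z)}|u_j|^6d\mu .
\]
The disc $B(z)$ lies in a region $|\Re w|\ll1$, $\Im w\ge1/2$. This region is covered by $O(1)$ fundamental domains, so the last integral is $O(\|u_j\|_6^6)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sup}]
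By Theorem \ref{main}, the number of $j$ with $T/2<t_j\le T$ and $\|u_j\|_6>t_j^\delta$ is $O(T^{2-6\delta+\eps})$. Consider any other $j$ in this range. For $p\le6$ the claim follows from H\"older's inequality, since the surface has finite area. For $p\ge6$, Lemma \ref{bern} gives
\[
\|u_j\|_p\le\|u_j\|_6^{6/p}\|u_j\|_\infty^{1-6/p}\ll t_j^{1/3-2/p}\|u_j\|_6\le t_j^{1/3-2/p+\delta}.\qedhere
\]
\end{proof}

\appendix
\section{Special functions}

We record three facts about the integral $I_s(n,z)$ in \eqref{poisson}, for $n\ne0$. It converges as an improper integral when $\Re s>0$, and Basset's formula \cite[8.432.5]{GR07} gives
\begin{equation}\label{basset}
I_s(n,z)=\frac{2\pi^s}{\Gamma(s)}|n|^{s-1/2}\sqrt y\,K_{s-1/2}(2\pi|n|y)\,e(nx).
\end{equation}
From \eqref{basset} and the recurrence $wK_\nu'(w)=\nu K_\nu(w)-wK_{\nu+1}(w)$ we get
\begin{equation}\label{shift}
sI_s(n,z)-y\,\partial_yI_s(n,z)=2sy\,I_{s+1}(n,z).
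\end{equation}
Finally, let $s=1/2+it$ with $t>0$. We have
\[
I_{s+1}(n,z)=y^{-s}e(nx)\int_\RR(1+\xi^2)^{-s-1}e(ny\xi)\,d\xi .
\]
We move the contour to $\Im\xi={\rm sgn}(n)/2$. On this line $\Re(1+\xi^2)=3/4+(\Re\xi)^2$, so $|\arg(1+\xi^2)|\le\pi/2$. Therefore
\begin{equation}\label{decay}
I_{s+1}(n,z)\ll y^{-1/2}e^{\pi t/2-\pi|n|y}.
\end{equation}

\end{document}
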